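\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\mF}{\mathcal{F}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\uE}{\underline{E}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\coM}{\mathrm{coMack}_{\mathcal{F}}G}
\newcommand{\K}{\widetilde{K}_0}

\title[Finiteness properties for proper actions]{Finiteness properties for proper actions and cohomological Mackey functors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

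\begin{abstract}
We show that a group is of type $FP_\infty$ relative to its finite subgroups if and only if it is of type $FP_\infty$, it has finitely many conjugacy classes of subgroups of prime power order, and the Weyl group of every non-trivial finite $p$-subgroup is of type $FP_\infty$ over $\Fp$. Leary and Nucinkis conjectured that the first two conditions suffice. We prove this for groups of finite relative cohomological dimension and disprove it in general. A twisted form of the counterexample gives groups whose classifying space for proper actions is finitely dominated but has no cocompact model.
\end{abstract}
\maketitle

\section{Introduction}

This paper takes the method by which Degrijse \cite{Deg} compared cohomological dimensions for proper actions and applies it to problems of finite generation, which are not treated there. Let $G$ be a discrete group and $\mF$ its family of finite subgroups. The Bredon cohomology $\rH^*_\mF(G,-)$ can be evaluated on fixed point functors, on cohomological Mackey functors, on Mackey functors, or on arbitrary modules over the orbit category. The central idea of \cite{Deg} is to coresolve a coefficient module by Mackey functors coinduced from the Weyl groups $W_G(H)=N_G(H)/H$. Each step disposes of the subgroups $H$ of one more length, and each coinduced term has the relative cohomology of a Weyl group. A statement about $G$ is thereby reduced to statements about its Weyl groups.

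On the geometric side, a model for $\uE G$ is a $G$-CW-complex with finite stabilizers in which every finite subgroup has contractible fixed point set. A model is \emph{finite} if it has finitely many orbits of cells, and \emph{of finite type} if this holds in each dimension. We call $\uE G$ \emph{finitely dominated} if it is a $G$-homotopy retract of a finite $G$-CW-complex. L\"uck proved that a model of finite type exists if and only if $G$ has finitely many conjugacy classes of finite subgroups and all their Weyl groups are finitely presented and of type $FP_\infty$ \cite[Th.~4.2]{Luck}. We settle two problems that lie on either side of this theorem.

The first concerns the weaker finiteness condition attached to fixed point functors. Following Nucinkis \cite{Nuc}, one says that $G$ is \emph{of type $\mF FP_\infty$} if $\Z$ has a resolution by finitely generated $\mF$-projective $G$-modules that splits over every finite subgroup. Leary and Nucinkis \cite{LN2} showed that the corresponding condition in degree zero holds exactly when $G$ has finitely many conjugacy classes of subgroups of prime power order. They conjectured that a group with this property is of type $\mF FP_\infty$ as soon as it is of type $FP_\infty$.

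The second problem is whether a finitely dominated $\uE G$ always has a finite model. It is what remains after the algebraic descriptions of finite type and finite dimension in \cite{Luck,LM}, and it is the version for proper actions of the classical question whether type $FP$ implies type $FL$. The groups of type $VF$ in \cite{LN1} that have no finite model already fail to have one of finite type. For elementary amenable groups the answer is positive \cite{KMN}. To our knowledge, no counterexample was known.

The closest earlier work on the first problem is due to St.~John-Green \cite{SJG}. He expressed type $\mF FP_n$ through cohomological Mackey functors and, over the field $\Fp$, characterized it by Weyl groups. Running Degrijse's induction inside the category of cohomological Mackey functors gives the integral statement.

\begin{thma}
A group $G$ is of type $\mF FP_\infty$ if and only if the following hold.
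\begin{itemize}
\item[(i)] $G$ is of type $FP_\infty$.
\item[(ii)] $G$ has finitely many conjugacy classes of subgroups of prime power order.
\item[(iii)] For every prime $p$ and every non-trivial finite $p$-subgroup $P$, the group $W_G(P)$ is of type $FP_\infty$ over $\Fp$.
\end{itemize}
\end{thma}

The conjecture thus asserts that (iii) follows from (i) and (ii). For groups of finite virtual cohomological dimension this is a consequence of work of Hamilton \cite{Ham}. We write $\mF\mathrm{cd}(G)$ for the cohomological dimension of $G$ relative to $\mF$.

\begin{thmb}\leavevmode
\begin{itemize}
\item[(1)] The conjecture of Leary and Nucinkis holds for all groups $G$ with $\mF\mathrm{cd}(G)<\infty$.
\item[(2)] It is false in general. For every prime $p$ there is a group $G=N\rtimes C_p$, with $N$ torsion-free of type $F_\infty$, that has a single conjugacy class of non-trivial finite subgroups and is not of type $\mF FP_\infty$.
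\end{itemize}
\end{thmb}

The group $N$ is the kernel of a homomorphism $A_L\rtimes\Lambda\to\Z$, where $A_L$ is a right-angled Artin group and $\Lambda$ acts on the flag complex $L$. In Theorem~B this homomorphism vanishes on $\Lambda$. By letting it be non-zero on $\Lambda$, we answer the second problem in the negative. Here $\sigma$ is the finiteness obstruction recalled in Section~2.

\begin{thmc}
Let $\Gamma$ be a group with a finite model for $\uE\Gamma$, and let $x\in\K(\Z\Gamma)$ be non-zero. There is a group $G=N\rtimes\Gamma$, with $N$ torsion-free, such that $\uE G$ is finitely dominated and $\sigma(\uE G)$ is the image of $x$ under the injection $\K(\Z\Gamma)\to\K(\Z G)$. In particular, there is no finite model for $\uE G$.

If $\Gamma$ is finite, then moreover $N$ has a finite classifying space, $\uE G$ has a $3$-dimensional model, and the normalizer of every non-trivial finite subgroup of $G$ lies in a conjugate of $\Gamma$.
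\end{thmc}

One can take $\Gamma=C_{23}$, since $\K(\Z C_{23})\cong\Z/3$. The resulting group has no finite free resolution even in the category of Mackey functors or of cohomological Mackey functors (Proposition~\ref{prop:noFL}). We do not decide the classical question for torsion-free groups. Theorem~C shows that its finitely presented form is equivalent to the vanishing of $\K(\Z\Gamma)$ for all groups $\Gamma$ with a finite classifying space (Corollary~\ref{cor:tf}).

Our constructions descend from the kernels of Bestvina and Brady \cite{BB} and their extensions in \cite{LN1,Leary}. Finiteness properties of the ambient groups $A_L\rtimes\Lambda$, including wreath products with Thompson's group, were studied in \cite{BCK,KMa}. Theorem~C also uses Mather's mapping torus trick \cite{Mat}. Its proof is independent of Theorem~A.

\section{Preliminaries}

\subsection*{Cohomological Mackey functors}
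We use the conventions of \cite[Sec.~2]{Deg}. A Mackey functor $M$ has a value $M(G/H)$ for each $H\in\mF$. A $G$-map $\alpha:G/S\to G/H$ induces a restriction $\alpha^*$ and a transfer $\alpha_*$, and these satisfy the Mackey formula for pullbacks of $G$-sets. The functor is \emph{cohomological} if $\alpha_*\alpha^*$ is always multiplication by $|H|/|S|$. Such functors form an abelian category $\coM$ in which kernels, cokernels and direct limits are computed objectwise. We write $\rH^*_\mF(G,M)$ for the Bredon cohomology of the contravariant part of $M$.

A $G$-module $V$ has a fixed point functor $\underline V\in\coM$, with $\underline V(G/H)=V^H$. By a \emph{permutation module} we mean a direct sum of modules $\Z[G/H]$ with $H\in\mF$. For $M\in\coM$, evaluation at the trivial coset is an isomorphism
\begin{equation}\label{eq:yoneda}
\Hom(\underline{\Z[G/H]},M)\cong M(G/H).
\end{equation}
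Surjectivity is shown in the proof of \cite[Prop.~4.4]{Deg}. Injectivity holds because $\Z[G/H]^S$ is spanned by $S$-orbit sums, which arise from the trivial coset by restriction and transfer. So the functors $\underline{\Z[G/H]}$ are projective generators of $\coM$.

Let $C_*=C_*(\uE G)$. The augmented complex $C_*\to\Z$ is contractible over every finite subgroup. Hence $\underline{C_*}\to\underline\Z$ is a projective resolution in $\coM$, and (\ref{eq:yoneda}) gives
\begin{equation}\label{eq:ext}
\rH^n_\mF(G,M)\cong\rH^n(\Hom(\underline{C_*},M))=\mathrm{Ext}^n_{\coM}(\underline\Z,M).
\end{equation}
A $G$-module is \emph{$\mF$-projective} if it is a summand of a sum of modules induced from finite subgroups. Any resolution of $\Z$ by such modules that splits over every finite subgroup is chain homotopy equivalent to $C_*$.

\subsection*{Null systems}
A \emph{null system} is a directed system $(M_\lambda)$ with direct limit zero. A functor $T$ \emph{kills} this system if $\varinjlim T(M_\lambda)=0$. By the Bieri--Eckmann criterion \cite[Th.~1.3]{Bieri}, a group $W$ is of type $FP_\infty$ over a commutative ring $k$ if and only if each $\rH^n(W,-)$ kills all null systems of $kW$-modules. The relative version is essentially contained in \cite{Nuc,SJG}, and we include a proof.

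\begin{lemma}\label{lem:BE}
A group $G$ is of type $\mF FP_\infty$ if and only if each $\rH^n_\mF(G,-)$ kills all null systems in $\coM$.
\end{lemma}
\begin{proof}
Suppose that $G$ is of type $\mF FP_\infty$. Then the identity of $C_*$ is homotopic to a chain map $f$ that factors through a complex of finitely generated modules. So $f(C_n)$ lies in a finitely generated permutation submodule $C_n'$ of $C_n$. By (\ref{eq:yoneda}), the functor $\Hom(\underline{C_n'},-)$ kills every null system $(M_\lambda)$. Therefore any cocycle $c:\underline{C_n}\to M_\lambda$ is cohomologous to a cocycle, namely $c\circ\underline f$, that becomes zero further along the system.

For the converse we construct, by induction, a resolution $\underline{P_*}\to\underline\Z$ in which each $P_n$ is a finitely generated permutation module. Suppose it has been built below degree $n$, and let $K\subseteq\underline{P_{n-1}}$ be the last kernel. For $n=0$ put $K=\underline\Z$ and $P_{-1}=0$. By (\ref{eq:ext}) there is an exact sequence
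\[ \Hom(\underline{P_{n-1}},-)\to\Hom(K,-)\to\rH^n_\mF(G,-), \]
so $\Hom(K,-)$ kills null systems. Apply this to the quotients of $K$ by its finitely generated subfunctors. One of the quotient maps must be zero. Thus $K$ is finitely generated, and we can choose $P_n$. Finally, $\underline{P_*}$ and $\underline{C_*}$ are homotopy equivalent resolutions. Evaluation at $G/e$ shows that $P_*\to\Z$ splits over every finite subgroup.
\end{proof}

\subsection*{Finiteness obstructions}
A chain complex of $\Z G$-modules is \emph{perfect} if it is chain homotopy equivalent to a bounded complex $P_*$ of finitely generated projectives. It then has a well-defined class $\sum(-1)^i[P_i]\in\K(\Z G)$. For a proper $G$-CW-complex $X$, let $X^{\mathrm{sing}}$ be the subcomplex of points with non-trivial stabilizer. If the free complex $C_*(X,X^{\mathrm{sing}})$ is perfect, we denote its class by $\sigma(X)$. This is a $G$-homotopy invariant, it vanishes when $X$ is finite, and it is additive on homotopy pushouts.

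We use the following theorem of Wall \cite{Wall}. Let $\Gamma$ be finitely presented, and let $L$ be a simply connected free $\Gamma$-CW-complex with $C_*(L)$ perfect. Then $L/\Gamma$ is finitely dominated and homotopy equivalent to a complex with finitely many cells in each dimension. It is homotopy equivalent to a finite complex if and only if $\sigma(L)=0$.

If $\uE G$ has a model $X$ of finite type and a model of dimension $n$, then it is dominated by the $n$-skeleton of $X$, by cellular approximation. So it is finitely dominated.

\section{A criterion for relative type $FP_\infty$}

Let $\mP$ be the set of subgroups of $G$ of prime power order, the trivial subgroup included. Put $k_P=\Z$ if $P$ is trivial, and $k_P=\Fp$ if $P$ is a non-trivial $p$-group. As in \cite{Deg}, let $l(H)$ be the largest length of a chain of subgroups of $H\in\mF$, and let
\[ \xi(M)=\inf\{\,l(H)\mid M(G/H)\neq0\,\}, \qquad \xi(0)=\infty. \]
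The functors $D^0_P$ below are the coinduced functors of \cite[Lemma~3.3]{Deg}, which for finite groups appear in \cite{HPY}. We need two further observations: they are cohomological when the coefficients are taken over $k_P$, and their derived functors are supported on longer subgroups.

\begin{lemma}\label{lem:D}
Let $P\in\mP$ and $W=W_G(P)$. There are functors $D^t_P$, for $t\geq0$, from $k_PW$-modules to $\coM$ with the following properties.
\begin{itemize}
\item[(1)] $D^0_PV(G/H)=\mathrm{Map}_W((G/H)^P,V)$.
\item[(2)] Each $D^t_P$ takes null systems to null systems.
\item[(3)] $\xi(D^t_PV)>l(P)$ for $t>0$.
\item[(4)] There is a first quadrant spectral sequence, natural in $V$,
\[ E_2^{s,t}=\rH^s_\mF(G,D^t_PV)\Longrightarrow\rH^{s+t}(W,V). \]
\end{itemize}
\end{lemma}
\begin{proof}
Define $D^0_PV$ by (1). For $\alpha:G/S\to G/H$, let $\alpha^*$ be composition with $\alpha^P:(G/S)^P\to(G/H)^P$, and let $\alpha_*$ be summation over the fibers of $\alpha^P$. Taking $P$-fixed points preserves pullbacks and disjoint unions, so this is a Mackey functor. The composite $\alpha_*\alpha^*$ multiplies the value at $x$ by $|\alpha^{-1}(x)^P|$. In $k_P$ this number equals $|\alpha^{-1}(x)|=|H|/|S|$. Hence $D^0_PV$ is cohomological.

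Choose a free $k_PW$-resolution $F_*\to k_P$ and let $W$ act diagonally on $I^*=\Hom_{k_P}(F_*,V)$. Define $D^t_PV=\rH^t(D^0_PI^*)$. For $t=0$ this agrees with the previous definition, and in general
\[ D^t_PV(G/H)\cong\prod_{x\in W\backslash(G/H)^P}\rH^t(W_x,V). \]
The product is finite, because the $W$-orbit of $gH$ is determined by the subgroup $g^{-1}Pg$ of $H$. The stabilizer of $gH$ is the finite group $(N_G(P)\cap gHg^{-1})/P$. This proves (2). If $l(H)\leq l(P)$, then every $gH\in(G/H)^P$ satisfies $gHg^{-1}=P$ and so has trivial stabilizer. This proves (3).

For (4), consider the double complex of Bredon cochains
\[ \Hom_\mF\big(C_s(\uE G^-),D^0_PI^t\big)\cong\Hom_{k_PW}\big(C_s(\uE G^P)\otimes F_t,V\big). \]
Taking cohomology first in $t$ and then in $s$ gives the stated $E_2$-term. Since $\uE G^P$ is contractible, $C_*(\uE G^P)\otimes F_*$ is a free $k_PW$-resolution of $k_P$. So the total cohomology is $\rH^*(W,V)$.
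\end{proof}

\begin{lemma}\label{lem:j}
Let $M\in\coM$ satisfy $\xi(M)\geq d$, and let $\mP_d$ be a set of representatives of the conjugacy classes of groups of length $d$ in $\mP$.
\begin{itemize}
\item[(1)] Let $l(H)=d$. If $H\notin\mP$ then $M(G/H)=0$, and if $H\in\mP$ then $M(G/H)$ is a $k_HW_G(H)$-module.
\item[(2)] There is a morphism of Mackey functors, natural in $M$,
\[ j:M\to DM=\prod_{P\in\mP_d}D^0_P(M(G/P)), \]
with $\xi(\ker j)>d$ and $\xi(\mathrm{coker}\,j)>d$.
\end{itemize}
\end{lemma}
\begin{proof}
If $l(H)=d$, then $M$ vanishes on all proper subgroups of $H$. As $M$ is cohomological, the index of each proper subgroup annihilates $M(G/H)$. A non-trivial $p$-group has a subgroup of index $p$. If $H\notin\mP$, its Sylow subgroups are proper and their indices have no common factor. This gives (1).

View $x\in(G/H)^P$ as a $G$-map $G/P\to G/H$, and let the $P$-component of $j(m)$ be the $W$-map $x\mapsto x^*m$. Clearly $j$ commutes with restrictions. Let $\alpha:G/S\to G/H$ and $m\in M(G/S)$. The Mackey formula writes $x^*\alpha_*m$ as a sum over the orbits of the pullback of $x$ and $\alpha$. An orbit that does not map bijectively to $G/P$ contributes a transfer from a proper subgroup of $P$, which is zero. The other orbits correspond to the points $y\in(G/S)^P$ with $\alpha(y)=x$, and they contribute $y^*m$. So $j$ commutes with transfers.

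Now let $l(H)\leq d$. If $H$ is conjugate to some $P\in\mP_d$, then only that factor of $DM(G/H)$ can be non-zero, and $j$ is an isomorphism at $G/H$. Otherwise both $M(G/H)$ and $DM(G/H)$ vanish. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem A]
Call a null system in $\coM$ \emph{good} if it is killed by $\rH^n_\mF(G,-)$ for all $n$. In a short exact sequence of null systems, if two terms are good then so is the third. Conditions (i) and (iii) together say that $W_G(P)$ is of type $FP_\infty$ over $k_P$ for every $P\in\mP$.

Assume that $G$ is of type $\mF FP_\infty$, so that all null systems are good by Lemma~\ref{lem:BE}. Let $P\in\mP$ and let $(V_\lambda)$ be a null system of $k_PW_G(P)$-modules. The direct limit of the spectral sequences in Lemma~\ref{lem:D} has zero $E_2$-term. Hence $\varinjlim\rH^*(W_G(P),V_\lambda)=0$, and (i) and (iii) follow. Condition (ii) is in \cite{LN2}; the argument is as follows. The proof of Lemma~\ref{lem:BE} gives a finitely generated permutation module $\Z[\Delta]$ and a map $\Z[\Delta]\to\Z$ that is onto on $H$-fixed points for all $H\in\mF$. A $p$-subgroup $P$ must fix a point of $\Delta$, since otherwise $\Z[\Delta]^P$ would map into $p\Z$. So each $P\in\mP$ is conjugate into one of finitely many finite groups.

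Conversely, assume (i)--(iii). We show by downward induction on $d$ that every null system $(M_\lambda)$ with $\xi(M_\lambda)\geq d$ for all $\lambda$ is good. By (ii) the lengths of the groups in $\mP$ are bounded. If $d$ exceeds this bound, then every $M_\lambda$ is zero by Lemma~\ref{lem:j}(1), and the induction starts.

Suppose the claim holds for $d+1$. For $P\in\mP_d$, the modules $V_\lambda=M_\lambda(G/P)$ form a null system of $k_PW_G(P)$-modules. By Lemma~\ref{lem:D}(2) and (3) and the induction hypothesis, $(D^t_PV_\lambda)$ is good for $t>0$. The limit spectral sequence therefore collapses, and
\[ \varinjlim\rH^n_\mF(G,D^0_PV_\lambda)\cong\varinjlim\rH^n(W_G(P),V_\lambda)=0. \]
As $\mP_d$ is finite, $(DM_\lambda)$ is a good null system. The kernels and cokernels of the maps $j:M_\lambda\to DM_\lambda$ form null systems, which are good by induction. Hence the images form a good system, and so does $(M_\lambda)$. The case $d=0$ and Lemma~\ref{lem:BE} complete the proof.
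\end{proof}

In finite dimensions, condition (iii) follows from a form of Smith theory. The case of finite virtual cohomological dimension is due to Hamilton \cite{Ham}.

\begin{proposition}\label{prop:smith}
Let $G$ be of type $FP_\infty$ over $k=\Fp$ and admit a finite dimensional model $X$ for $\uE G$. Then $W_G(P)$ is of type $FP_\infty$ over $k$ for every finite $p$-subgroup $P$.
\end{proposition}
\begin{proof}
Type $FP_\infty$ over $k$ passes in both directions between a group and a subgroup of finite index, and between a group and its quotient by a finite normal subgroup \cite[Sec.~2]{Bieri}. We use induction on $|P|$, the trivial case being clear. Choose a central subgroup $E=\langle s\rangle$ of $P$ of order $p$, and let $Z=C_G(E)$. It suffices to show that $Z$ is of type $FP_\infty$ over $k$. Indeed, $X^E$ is a finite dimensional model for $\uE(Z/E)$, so induction then applies to $P/E\leq Z/E$. It shows that $N_Z(P)/P$ is of type $FP_\infty$ over $k$, and this group has finite index in $W_G(P)$.

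All chains in the rest of the proof have coefficients in $k$. Let $n=\dim X$. Take a resolution of $k$ by finitely generated free $kG$-modules, and a chain map from it to $C_*(X)$ over $k$. This map factors through the truncation $F_*$ of the resolution that has the cokernel of $\partial_{n+1}$ in degree $n$ and zero above. Its image lies in $C_*(X_0)$ for a cocompact $G$-subcomplex $X_0$. The composite $F_*\to C_*(X_0)\to k$ is a quasi-isomorphism.

For a bounded complex $A$ of $kZ$-modules, let $\widehat A$ be the total complex of
\[ \cdots\to A\xrightarrow{s-1}A\xrightarrow{1+s+\dots+s^{p-1}}A\xrightarrow{s-1}A\to\cdots. \]
This is a complex of $kZ$-modules because $s$ is central. Since $A$ is bounded, the construction preserves quasi-isomorphisms, and $\widehat A$ is acyclic if the terms of $A$ are free over $kE$. The latter applies to $C_*(X_0,X_0^E)$. It follows that $\widehat{C_*(X_0^E)}\to\widehat k$ is a split epimorphism in the derived category of $kZ$. For these two complexes the displayed maps are zero, so this epimorphism is the direct sum of all shifts of the augmentation $C_*(X_0^E)\to k$. Hence the augmentation itself is a split epimorphism in the derived category.

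Consequently $\rH^*(Z,V)$ is a natural direct summand of the equivariant cohomology $\rH^*_Z(X_0^E;V)$, for $kZ$-modules $V$. The group $Z$ has finite index in $N_G(E)$, so it acts on $X_0^E$ with finitely many orbits of cells, and the stabilizers are finite. Thus $\rH^*_Z(X_0^E;-)$ kills null systems, and so does $\rH^*(Z,-)$.
\end{proof}

\begin{proof}[Proof of Theorem B(1)]
Let $G$ satisfy (i) and (ii), with $\mF\mathrm{cd}(G)<\infty$. By (ii) the orders of the finite subgroups of $G$ are bounded, and hence so are their lengths. Weyl groups satisfy $\mF\mathrm{cd}(W_G(H))\leq\mF\mathrm{cd}(G)$, so the bound
\[ \underline{\mathrm{cd}}(G)\leq\max_{H\in\mF}\{\mF\mathrm{cd}(W_G(H))+l(H)\} \]
of \cite[Th.~A]{Deg} shows that the Bredon cohomological dimension is finite. By \cite[Th.~0.1]{LM} there is a model for $\uE G$ of dimension $\max\{3,\underline{\mathrm{cd}}(G)\}$. Now Proposition~\ref{prop:smith} gives (iii), and Theorem~A applies.
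\end{proof}

\begin{remark}
Groups of type $FP_\infty$ in Kropholler's class $\mathrm{H}\mathfrak F$ have a finite dimensional model for $\uE G$ \cite{KM}. So the conjecture holds throughout that class.
\end{remark}

\section{Kernels in extensions of right-angled Artin groups}

Let $L$ be a flag complex, possibly infinite, and let $A_L$ be its right-angled Artin group. Suppose a group $\Lambda$ acts simplicially on $L$, in such a way that the stabilizer $\Lambda_\tau$ of each simplex $\tau$ fixes the vertices of $\tau$. Put $\widehat G=A_L\rtimes\Lambda$. Given a homomorphism $\psi:\Lambda\to\Z$, let $\chi:\widehat G\to\Z$ be the homomorphism that extends $\psi$ and sends each vertex of $L$ to $1$. We define
\[ B(L,\Lambda,\psi)=\ker\chi. \]

A simplex $\tau$ of $L$ with $|\tau|$ vertices generates a subgroup $A_\tau\cong\Z^{|\tau|}$ of $A_L$, and we put $A_\emptyset=\{e\}$. Let $\Phi$ be the order complex of the poset of all cosets $aA_\tau$, where $a\in A_L$ and $\tau$ may be empty. Let $\Phi'$ be the subcomplex spanned by the cosets with $\tau\neq\emptyset$. The group $\widehat G$ acts on both by $(b\lambda)\cdot aA_\tau=b\lambda(a)A_{\lambda\tau}$.

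\begin{lemma}\label{lem:Phi}
Write $B=B(L,\Lambda,\psi)$ and let $CL$ be the cone on $L$.
\begin{itemize}
\item[(1)] $\Phi$ is contractible. If $L$ is finite dimensional, then $\Phi^H$ is contractible for every finite subgroup $H$ of $\widehat G$.
\item[(2)] $\Phi$ is obtained from $\Phi'$ by attaching $\widehat G\times_\Lambda CL$ along $\widehat G\times_\Lambda L$.
\item[(3)] The $B$-orbits of $i$-simplices of $\Phi'$ correspond to the $\Lambda$-orbits of chains $\tau_0\subsetneq\dots\subsetneq\tau_i$ of non-empty simplices of $L$. The corresponding stabilizer in $B$ is isomorphic to $\Z^{|\tau_0|-1}\times\Lambda_{\tau_i}$.
\end{itemize}
\end{lemma}
\begin{proof}
The intervals of the poset make $\Phi$ a cube complex. For finite $L$ it is the modified Deligne complex of $A_L$, which is CAT(0) \cite[Th.~4.3.5]{CD}. In general $\Phi$ is the directed union of the complexes belonging to the finite full subcomplexes of $L$. So it is contractible and its links are flag. If $L$ is finite dimensional, $\Phi$ is therefore a complete CAT(0) space. Finite groups of isometries then have non-empty convex fixed point sets \cite[II.2.8]{BH}, which proves (1).

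The vertices outside $\Phi'$ form the orbit $\widehat G/\Lambda$ of $A_\emptyset$, and no two of them are adjacent. The link of $A_\emptyset$ is the barycentric subdivision of $L$. This is (2).

Each simplex of $\Phi'$ is an $A_L$-translate of a unique chain $A_{\tau_0}\subset\dots\subset A_{\tau_i}$, whose stabilizer in $\widehat G$ is $A_{\tau_0}\times\Lambda_{\tau_i}$. As $\tau_0\neq\emptyset$, we have $\chi(A_{\tau_0})=\Z$. So $B$ is transitive on each $\widehat G$-orbit of simplices. For a vertex $v$ of $\tau_0$, the stabilizer in $B$ is the product of $A_{\tau_0}\cap B$ and $\{v^{-\psi(\lambda)}\lambda\mid\lambda\in\Lambda_{\tau_i}\}$. This is (3).
\end{proof}

\begin{lemma}\label{lem:Finfty}
Suppose that $L$ is contractible, that $\Lambda$ has finitely many orbits of simplices in each dimension, and that each $\Lambda_\tau$ is of type $F_\infty$. Then $B(L,\Lambda,\psi)$ is of type $F_\infty$.
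\end{lemma}
\begin{proof}
By Lemma~\ref{lem:Phi}(1) and (2), $\Phi'$ is contractible. Let $\Phi'_m$ be the subcomplex spanned by the cosets with $1\leq|\tau|\leq m$. For $m\geq2$, one obtains $\Phi'_m$ from $\Phi'_{m-1}$ by coning off translates of the posets of cosets $aA_\rho\subsetneq A_\tau$, where $|\tau|=m$ and $\rho\neq\emptyset$. Such a coset amounts to a function $\tau\smallsetminus\rho\to\Z$. So this poset realizes the $(m-2)$-skeleton of the join of $m$ copies of $\Z$, which is $(m-3)$-connected. Up to homotopy, $\Phi'$ is thus obtained from $\Phi'_m$ by attaching cells of dimension at least $m$. Hence $\Phi'_m$ is $(m-2)$-connected.

By Lemma~\ref{lem:Phi}(3), the group acts cocompactly on $\Phi'_m$ with stabilizers of type $F_\infty$. Brown's criterion \cite{Brown} shows that it is of type $F_{m-1}$, for every $m$.
\end{proof}

Let $\mathbf F$ be Thompson's group, acting by order preserving bijections on the set $J$ of dyadic rationals in $(0,1)$. It is torsion-free and of type $F_\infty$ \cite{BG}. It is transitive on the $m$-element subsets of $J$, with stabilizers isomorphic to $\mathbf F^{m+1}$ \cite{CFP}.

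\begin{proof}[Proof of Theorem B(2)]
Let $L$ be the join of the discrete set $\{a,b\}$ and the discrete sets $\{d\}\times C_p$, for $d\in J$. This is a flag complex. It is contractible, since every finite subcomplex lies in the star of a vertex. Let $\mathbf F$ fix $a$ and $b$ and act on $J\times C_p$ through the first factor. By Lemma~\ref{lem:Finfty}, the torsion-free group $N=B(L,\mathbf F,0)$ is of type $F_\infty$.

Let $C_p=\langle s\rangle$ fix $a$ and $b$ and act on $J\times C_p$ by translation in the second factor. This action commutes with that of $\mathbf F$ and preserves $\chi$, so we can form $G=N\rtimes C_p$. Writing $U$ for the free group on the set $C_p$, we have
\[ G\leq F(a,b)\times\Big(\big(\textstyle\bigoplus_{J}U\big)\rtimes(\mathbf F\times C_p)\Big). \]

A non-trivial finite subgroup of $G$ is generated by an element $g$ of order $p$ that maps to $s$. The images of $g$ in the torsion-free groups $F(a,b)$ and $\mathbf F$ are trivial. So $g=ys$ with $y=(y_d)\in\bigoplus_JU$. Each $y_ds$ has order $p$ in $U\rtimes C_p\cong\Z*C_p$. It therefore equals $z_dsz_d^{-1}$ for some $z_d\in U$, and we take $z_d=e$ whenever $y_d=e$. With $z=(z_d)$, the element $za^{-\chi(z)}$ lies in $N$ and conjugates $s$ to $g$. Thus $G$ has one conjugacy class of non-trivial finite subgroups, and it satisfies (i) and (ii).

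The element $s$ fixes no non-trivial reduced word of $U$. Hence
\[ W_G(C_p)\cong C_N(s)=\ker\big(\chi:F(a,b)\to\Z\big)\times\mathbf F. \]
The first factor is free of infinite rank. So $W_G(C_p)$ is not of type $FP_1$ over $\Fp$, and by Theorem~A the group $G$ is not of type $\mF FP_\infty$.
\end{proof}

\section{Finitely dominated classifying spaces}

When $\psi=0$, the cones in Lemma~\ref{lem:Phi}(2) fall into infinitely many orbits under $B(L,\Lambda,\psi)$, which is why we needed $L$ to be contractible. When $\psi$ is onto they form a single orbit. It then suffices for $L$ to be finitely dominated, and the finiteness obstruction of $L$ passes to the group. The next lemma, a form of Mather's trick, supplies such complexes.

\begin{lemma}\label{lem:L}
Let $\Gamma$ be finitely presented and let $\Pi$ be a finitely generated projective $\Z\Gamma$-module. There is a simply connected flag complex $L$ of dimension at most $3$, with a free cocompact simplicial action of $\Gamma\times\Z$, that has the following property. Over $\Z\Gamma$, the complex $C_*(L)$ is homotopy equivalent to a complex of finitely generated projectives in degrees at most $2$, and $\sigma(L)=[\Pi]$.
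\end{lemma}
\begin{proof}
Write $\Pi$ as the image of an idempotent endomorphism $\varepsilon$ of $(\Z\Gamma)^r$. Let $Z_0$ be the Cayley complex of a finite presentation of $\Gamma$. Form $Z$ by attaching $r$ two-spheres at each vertex. Then $\pi_2(Z)=\rH_2(Z_0)\oplus(\Z\Gamma)^r$. So there is a cellular $\Gamma$-map $f:Z\to Z$ that is the identity on $Z_0$ and induces $\varepsilon$ on $\rH_2(Z,Z_0)=(\Z\Gamma)^r$.

Let $T$ be the mapping telescope of $\cdots\xrightarrow{f}Z\xrightarrow{f}Z\xrightarrow{f}\cdots$, infinite in both directions. It is simply connected and of dimension at most $3$, and $\Gamma\times\Z$ acts on it freely and cocompactly. It contains $Z_0\times\mathbb R$. The relative homology $\rH_*(T,Z_0\times\mathbb R)$ is the direct limit of $\rH_*(Z,Z_0)$ along $f$, which is $\Pi$ in degree $2$ and zero elsewhere. Hence $C_*(T)$ is homotopy equivalent over $\Z\Gamma$ to a complex
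\[ C_2(Z_0)\oplus\Pi\to C_1(Z_0)\to C_0(Z_0). \]
Choose a finite simplicial complex of dimension at most $3$ that is homotopy equivalent to $T/(\Gamma\times\Z)$. Let $L$ be the universal cover of its barycentric subdivision. Then $L$ is flag and equivariantly homotopy equivalent to $T$.
\end{proof}

\begin{proof}[Proof of Theorem C]
The group $\Gamma$ is finitely presented, because it has a finite model for $\uE\Gamma$. Choose $\Pi$ with $[\Pi]=-x$, and let $L$ be given by Lemma~\ref{lem:L}. Put $\Lambda=\Gamma\times\Z$, let $\psi$ be the projection onto $\Z$, and define
\[ G=B(L,\Lambda,\psi). \]
Then $G\cap\Lambda=\Gamma$, and $\widehat G\to\Lambda\to\Gamma$ restricts to a retraction of $G$ onto $\Gamma$. Its kernel $N$ lies in $A_L\rtimes\Z$ and is therefore torsion-free. The retraction also shows that $\K(\Z\Gamma)\to\K(\Z G)$ is injective.

Let $X$ be any model for $\uE G$. By Lemma~\ref{lem:Phi}(1), so is $\Phi\times X$. Since $\psi$ is onto, we have $\widehat G=G\Lambda$. So Lemma~\ref{lem:Phi}(2) presents $\Phi\times X$ as the union of
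\[ \Phi'\times X\quad\text{and}\quad G\times_\Gamma(CL\times X)\quad\text{along}\quad G\times_\Gamma(L\times X). \]
Here $CL\times X$ is a model for $\uE\Gamma$, and the projection $L\times X\to L$ is a $\Gamma$-homotopy equivalence.

By Lemma~\ref{lem:Phi}(3), $G$ has finitely many orbits of simplices in $\Phi'$. The stabilizer $S$ of an $i$-simplex is free abelian of rank $m=|\tau_0|-1$, and $i+m\leq\dim L\leq3$. As $S$ is torsion-free, there is a $G$-homotopy equivalence $G/S\times X\simeq G\times_S\mathbb R^m$. We make these replacements one orbit of cells at a time, as in \cite[Sec.~6.1]{Geo}. This shows that $\Phi'\times X$ is $G$-homotopy equivalent to a finite free $G$-CW-complex $Y$ of dimension at most $3$. We conclude that $\uE G$ is the homotopy pushout of a diagram
\begin{equation}\label{eq:pushout}
G\times_\Gamma\uE\Gamma\longleftarrow G\times_\Gamma L\longrightarrow Y.
\end{equation}

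The outer terms can be taken finite. The middle term is finite dimensional, and by Wall's theorem it is also $G$-homotopy equivalent to a complex of finite type. So $\uE G$ has a finite dimensional model and a model of finite type, and it is finitely dominated. Additivity gives
\[ \sigma(\uE G)=-\sigma(G\times_\Gamma L)=-[\Z G\otimes_{\Z\Gamma}\Pi]. \]
This is the image of $x$, so it is non-zero and there is no finite model.

Now let $\Gamma$ be finite, and take a point for $\uE\Gamma$. Dividing (\ref{eq:pushout}) by $N$ shows that $BN$ is the mapping cone of a map $L\to N\backslash Y$. The target is finite. The source is simply connected with finitely generated homology, so it is homotopy equivalent to a finite complex. Hence the same holds for $BN$.

By Lemma~\ref{lem:L}, the Bredon cohomology of $G\times_\Gamma L$ vanishes above degree $2$ for all coefficients. The Mayer--Vietoris sequence of (\ref{eq:pushout}) then gives $\underline{\mathrm{cd}}(G)\leq3$, and \cite[Th.~0.1]{LM} provides a $3$-dimensional model.

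Finally, a non-trivial finite subgroup $H$ of $G$ can fix only cone points of $\Phi$, since all other stabilizers are torsion-free. As $\Phi^H$ is contractible, it is a single cone point. The normalizer of $H$ fixes this point, and so lies in a conjugate of $\Gamma$.
\end{proof}

For $\Gamma$ of prime order $p$, Rim's theorem \cite{Rim} identifies $\K(\Z\Gamma)$ with the class group of $\Z[\zeta_p]$, which has order $3$ for $p=23$. In this case the obstruction survives when the category of coefficients is made smaller. Below, a \emph{finite} resolution has finite length and finitely generated terms.

\begin{proposition}\label{prop:noFL}
Let $G$ be the group of Theorem~C for $\Gamma=C_p$. Then $C_*(\uE G)$ is not chain homotopy equivalent to a bounded complex of finitely generated permutation modules. Consequently, $\underline\Z$ has no finite resolution in $\coM$ by sums of the functors $\underline{\Z[G/H]}$, and the Burnside functor has no finite resolution by free Mackey functors.
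\end{proposition}
\begin{proof}
Let $G$ act on $R=\Z[\zeta_p,1/p]$ through $C_p$. The only prime of $\Z[\zeta_p]$ above $p$ is principal, so $x$ has non-zero image in $\K(R)$. A non-trivial finite subgroup $H$ maps onto $C_p$, and therefore
\[ R\otimes_{\Z G}\Z[G/H]=R/(\zeta_p-1)=0. \]
It follows that $R\otimes_{\Z G}C_*(\uE G)=R\otimes_{\Z G}C_*(\uE G,\uE G^{\mathrm{sing}})$, and the class of this complex is the image of $x$. By the same formula, a bounded complex of finitely generated permutation modules becomes a finite free $R$-complex, of class zero. This proves the first claim.

A resolution of either of the other two kinds would be homotopy equivalent to the one defined by the cells of $\uE G$. For cohomological Mackey functors see Section~2, and for the Burnside functor see \cite[Th.~3.8]{MN}. Evaluating at $G/e$ would then contradict the first claim.
\end{proof}

For torsion-free groups, Theorem~C has the following consequence.

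\begin{corollary}\label{cor:tf}
The following statements are equivalent.
\begin{itemize}
\item[(1)] Every finitely dominated aspherical CW-complex is homotopy equivalent to a finite complex.
\item[(2)] $\K(\Z\Gamma)=0$ for every group $\Gamma$ with a finite classifying space.
\end{itemize}
\end{corollary}
\begin{proof}
If (2) fails for $\Gamma$, then the group $G$ of Theorem~C is torsion-free and $BG$ violates (1). Conversely, assume (2) and let $BG$ be finitely dominated. By \cite{Mat}, $G\times\Z$ has a finite classifying space. The group $\K(\Z G)$ is a retract of $\K(\Z[G\times\Z])=0$, so Wall's theorem gives (1).
\end{proof}

We end with two questions that our examples leave open.

\begin{question}
Is there a group $G$ such that $\uE G$ is finitely dominated, has no finite model, and $G$ has a finite index subgroup that is the fundamental group of a closed aspherical manifold?
\end{question}

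\begin{question}
The groups in Theorem~B(2) contain Thompson's group $\mathbf F$. Does the conjecture of Leary and Nucinkis hold for residually finite groups?
\end{question}

\end{document}
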